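\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\nn}{\mathsf n}
\newcommand{\dd}{\mathsf d}
\newcommand{\MM}{\mathsf M}
\newcommand{\pp}{\mathbf p}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\Re}{\operatorname{Re}}
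\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\par\medskip\noindent{\bf step #1} #2.\par\smallskip}

\title[Instability of pseudo conformal blow up]{The instability of pseudo conformal blow up for the $L^2$ critical NLS in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $H^1$ solutions of $i\pa_tu+\Delta u+u|u|^2=0$ in $\R^2$ with mass close to that of the ground state. We prove that \emph{every} such solution which blows up with the speed $\|\nabla u(t)\|_{L^2}\sim (T-t)^{-1}$ is unstable. It is an $H^1$ limit of log-log blow up solutions, or of solutions which live for a fixed time beyond $T$. In particular the corresponding data form a meagre set. We also prove that every $z^*\in H^1$ of small mass is the regular part of such a solution for which both instabilities occur. Merle, Rapha\"el and Szeftel had obtained the instability of the Bourgain--Wang solutions whose regular part is radial, smooth and flat at the blow up point.
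\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper concerns the focusing cubic Schr\"odinger equation in the plane,
\begin{equation}\label{nls}
i\pa_tu+\Delta u+u|u|^2=0,\qquad (t,x)\in\R\times\R^2 .
\end{equation}
We refer to \cite{Caz} for the Cauchy theory in $H^1$ and $L^2$. The flow preserves the mass, the energy and the momentum,
$$M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4,\qquad \pp(u)=\Im\int\bar u\,\nabla u .$$
On sets of solutions which are bounded in $H^1$ on a compact time interval, it is Lipschitz and weakly continuous. A solution scatters forward if $u\in L^4([t_0,+\infty)\times\R^2)$. This property is stable under small $L^2$ perturbations of the data.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$. Solutions with $M(u)<M(Q)$ are global \cite{W1}. By \cite{M}, an $H^1$ solution with $M(u)=M(Q)$ which blows up in finite time coincides, up to the symmetries, with
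$$S(t,x)=\frac1{|t|}Q\Big(\frac x{|t|}\Big)e^{i\frac{|x|^2}{4t}-\frac it}.$$
We say that a solution blows up at $T<+\infty$ with the \emph{pseudo conformal speed} if, as is the case for $S$,
\begin{equation}\label{speed}
0<\liminf_{t\uparrow T}\,(T-t)\|\nabla u(t)\|_{L^2}\le\limsup_{t\uparrow T}\,(T-t)\|\nabla u(t)\|_{L^2}<+\infty .
\end{equation}

\subsection{Known dynamics near the ground state}

Throughout the paper, $\alpha^*>0$ is a small universal constant and
$$\UU=\{u_0\in H^1:\ \|u_0\|_{L^2}<\|Q\|_{L^2}+\alpha^*\}.$$

{\it (i) Log-log blow up.} We shall use the following result. See also \cite[Section 2.2]{MMRS} for a summary.

\begin{Thm}[Merle, Rapha\"el \cite{MR1,MR2,MR3,MR4,R}]\label{MRthm}
A solution with data in $\UU$ which blows up at $T<+\infty$ satisfies either $\|\nabla u(t)\|_{L^2}\ge c(u)/(T-t)$ near $T$, or the log-log law
$$\|\nabla u(t)\|_{L^2}=\|\nabla Q\|_{L^2}\sqrt{\frac{\log|\log(T-t)|}{2\pi(T-t)}}\,(1+o(1)).$$
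The data in $\UU$ which lead to the log-log law form an open subset of $H^1$.
\end{Thm}

In both cases, $u(t)$ minus a modulated ground state converges in $L^2$ as $t\to T$. The limit, which we call the regular part, belongs to $H^1$ outside the log-log regime \cite{MR5}.

\medskip
{\it (ii) Pseudo conformal blow up.} Bourgain and Wang \cite{BW} built solutions with $u(t)-S(t)\to z^*$, where $z^*$ is smooth, decays, and vanishes to high order at the origin. Blow up with the speed \eqref{speed} has been conjectured to be unstable, and more precisely to have codimension one, see \cite{KS,MRS,MMRS}. Merle, Rapha\"el and Szeftel \cite{MRS} proved instability for the Bourgain--Wang solutions with $z^*$ radial and small in a high Sobolev norm. These solutions are on the boundary of both the scattering set and the log-log set.

The flatness of $z^*$ decouples the bubble from the regular part. It is also assumed in the multi-bubble construction of R\"ockner, Su and Zhang \cite{RSZ}. In dimension one, Krieger and Schlag \cite{KS} constructed a large family of pseudo conformal solutions, and Martel and Naumkin \cite{MN} obtained a particular non flat regular part. For other equations, analogues of \cite{MRS} are proved in \cite{KK,KKP}, and blow up with a prescribed regular part is studied in \cite{JLR,KKO}. We know of no earlier instability result for general solutions of \eqref{nls} satisfying \eqref{speed}, and of no construction for general $z^*\in H^1$.

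\subsection{Statement of the results}

Our main result is the conjectured instability, for all data in $\UU$.

\begin{Thm}[Instability of pseudo conformal blow up]\label{main}
Let $u_0\in\UU$, and assume that the solution with $u(0)=u_0$ blows up at $T>0$ with the speed \eqref{speed}.

\noindent{\rm (i) Instability.} There are solutions $u_n$ with $u_n(0)\to u_0$ in $H^1$ such that one of the following holds:
\begin{itemize}
\item[(a)] each $u_n$ blows up in the log-log regime, at a time $T_n\to T$;
\item[(b)] each $u_n$ exists on $[0,T+\tau_0]$, where $\tau_0>0$ is independent of $n$.
\end{itemize}
The set of data in $\UU$ which lead to \eqref{speed} is meagre in $H^1$.

\noindent{\rm (ii) Asymptotics.} There are $z^*\in H^1$, $\ell>0$, $\xi\in\R^2$ and parameters $(\la,x,\gamma)(t)$ such that, as $t\to T$, we have $\la\to0$, $\la_t\to-\ell$, $x_t\to2\xi$ and
\begin{equation}\label{asym}
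u(t)-\frac{e^{i\gamma}}{\la}\Big(Qe^{-i\ell\la\frac{|y|^2}4+i\la\xi\cdot y}\Big)\Big(\frac{\cdot-x(t)}{\la}\Big)\to z^*\quad\text{in }H^1 .
\end{equation}

\noindent{\rm (iii) Scattering.} Normalize $\ell=1$ and $\xi=0$ by the symmetries. If $\|z^*\|_{H^1}\le\alpha_0$, where $\alpha_0>0$ is universal, then in case {\rm (b)} the $u_n$ may be chosen to scatter forward.
\end{Thm}

The second result shows that every small $H^1$ function is a regular part, and that it is attained by a solution which is unstable on both sides.

\begin{Thm}[Threshold solutions with arbitrary regular part]\label{main2}
Let $z^*\in H^1$ with $\|z^*\|_{L^2}<\alpha^*$. There are $t_0<0$ and a solution $u\in\mathcal C([t_0,0),H^1)$ which satisfies \eqref{speed} and \eqref{asym} with $T=0$, $\ell=1$, $\xi=0$ and $x(t)\to0$. Moreover, there are solutions $u_n^\pm$ with $u_n^\pm(t_0)\to u(t_0)$ in $H^1$ such that:
\begin{itemize}
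\item $u_n^+$ blows up in the log-log regime at a time $T_n\to0$;
\item $u_n^-$ exists on $[t_0,|t_0|]$.
\end{itemize}
If $\|z^*\|_{H^1}\le\alpha_0$, then $u$ and $u_n^\pm$ scatter backwards, and $u_n^-$ is global and scatters forward.
\end{Thm}

{\it Comments on the results}

\medskip
{\it 1. Comparison with \cite{BW,MRS}.} Theorem \ref{main2} removes the symmetry, smoothness, decay and flatness assumptions on $z^*$. By Theorem \ref{main}(ii), the space $H^1$ cannot be enlarged. Our perturbations form sequences in $H^1$, whereas \cite{MRS} gives a curve of finite variance data.

\medskip
{\it 2. What is not proved.} We do not show that both (a) and (b) occur for every solution in Theorem \ref{main}, nor that these solutions form a manifold. No uniqueness is claimed in Theorem \ref{main2}. We also do not treat blow up faster than \eqref{speed}, whose existence in $\UU$ is listed as an open problem in \cite{MMRS}. By Theorems \ref{MRthm} and \ref{main}, such faster rates are the only possible obstruction to the log-log law being generic among blow up solutions in $\UU$.

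\medskip
{\it 3. Spectral input.} We use the coercivity of the linearized energy and the spectral property \eqref{SP} below. The proof of the latter in \cite{FMR} is numerically assisted. Theorem \ref{MRthm}, and hence \cite{MRS}, rely on the same property.

\subsection{Strategy of the proof}

For rough $z^*$ we have no useful estimate on the difference of two solutions up to the blow up time. The proof avoids such estimates.

\step{1}{A linear estimate without loss}
We freeze the trajectory $(\la,x,\gamma)(t)$ of a bubble with $\la\sim T-t$, and prove that the resulting linear flow for the radiation is bounded on $H^1$ in both time directions. A direct energy estimate loses a power of $T-t$. To remove this loss we show that the bubble acts on the radiation as a point source. The strength of the source solves a Volterra equation with a positive logarithmic kernel.

\step{2}{Exit from the pseudo conformal regime}
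It follows that the radiation of nearby solutions stays close to $z^*$ in $H^1$. The speed $\mu\approx-\la_t$ then obeys $\la\mu_t\approx\mu^2-\ell^2$. A solution which leaves the region $\mu\approx\ell$ either blows up in the log-log regime or defocuses.

\step{3}{Flattening the radiation}
Suppose that no solution near $u$ leaves this region. In dimension two, smooth functions which vanish near a given point are dense in $H^1$. Using step 1 and the Schauder--Tychonoff theorem, we perturb the data so that the radiation is of this type at a very late time. Freezing coefficients in order to apply a fixed point theorem is a classical device in control theory, see \cite{Z}. For a flat radiation, the explicit deformation of \cite{MRS} produces a nearby solution which does leave the region, and this is a contradiction.

\medskip
Section \ref{seclin} contains the linear theory and section \ref{secdyn} the nonlinear dynamics. The theorems are proved in section \ref{secproof}. The stability estimate for flat radiation is proved in Appendix A.

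\medskip
\noindent{\bf Notations.} We write $f=f_1+if_2$, $(f,g)=\Re\int f\bar g$, $\Lambda=1+y\cdot\nabla$ and $c_Q=\frac14\|yQ\|_{L^2}^2$. Operators are $\R$-linear. We let
$$Vf=2Q^2f+Q^2\bar f,\qquad L=-\Delta+1-V,\qquad \A=-iL,$$
and we let $\rho$ be the real radial solution of $L\rho=|y|^2Q$. Then
\begin{equation}\label{kernel}
\begin{gathered}
\A(iQ)=0,\quad \A\Lambda Q=2iQ,\quad \A(i|y|^2Q)=-4\Lambda Q,\quad \A\rho=-i|y|^2Q,\\
\A\nabla Q=0,\quad \A(iyQ)=-2\nabla Q .
\end{gathered}
\end{equation}
The form $(if,g)$ is nondegenerate on the real span $\N$ of $iQ,\Lambda Q,i|y|^2Q,\rho,\pa_jQ,iy_jQ$. We let $X=\{f:(if,\N)=0\}$, and $P$ is the projection onto $X$ along $\N$. It commutes with $\A$. We set
$$|f|_\loc=\|\jy^{-2}f\|_{L^2},\qquad \|f\|_\HH^2=\|\nabla f\|_{L^2}^2+|f|_\loc^2 .$$
An operator $\K$ is \emph{localized of order $m$} if $\jy^k\K\jy^k$ is bounded from $H^a$ to $H^{a-m}$ for all integers $k,a$. The letter $\theta$ denotes small positive universal constants.

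We denote by $\pi_{\le N}$ and $\pi_{>N}$ the sharp frequency projections. Since points have zero capacity in $\R^2$, we may choose $\vartheta_N\in\mathcal C_c^\infty$, equal to $1$ near the origin, with $H^1$ norm so small that
\begin{equation}\label{flatten}
\Pi_{N,x_0}=(1-\vartheta_N(\cdot-x_0))\,\pi_{\le N}\quad\text{satisfies}\quad\|\Pi_{N,x_0}f-\pi_{\le N}f\|_{H^1}\le N^{-1}\|f\|_{L^2}.
\end{equation}

\section{The linearized flow near a collapsing bubble}\label{seclin}

\subsection{A homogeneous energy}

We recall some elementary facts. The space $\mathcal C_c^\infty$ is dense in $\HH$, and
\begin{equation}\label{loggrowth}
\|f\|_{L^2(R<|y|<2R)}\lesssim R\sqrt{\log R}\,\|f\|_\HH\qquad(R\ge2).
\end{equation}
In particular, the norm $|\cdot|_\loc$ is compact on $\HH$. We also have the weighted Poincar\'e inequality $\inf_{c\in\mathbb C}|f-c|_\loc\lesssim\|\jy^{-1/2}\nabla f\|_{L^2}$. Since $\int Q=-\int\Lambda Q\neq0$, the space $X$ contains no nonzero constant, and therefore
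\begin{equation}\label{poinc}
|f|_\loc\lesssim\|\jy^{-1/2}\nabla f\|_{L^2}\quad\text{for }f\in X\cap\HH .
\end{equation}

We use two known coercivity properties. First, $(Lf,f)\gtrsim\|f\|_{H^1}^2$ on $X\cap H^1$, see \cite{W2}. Second, by \cite{FMR} (see also \cite[Spectral Property 1]{YRZ}),
\begin{equation}\label{SP}
H(f):=(Lf,\Lambda f)=\int|\nabla f|^2+\int Q\,y\cdot\nabla Q\,(3f_1^2+f_2^2)\gtrsim\|f\|_\HH^2
\end{equation}
whenever $f_1\perp Q,\Lambda Q,yQ$ and $f_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$. The weight $e^{-|y|}$ used there gives a norm equivalent to that of $\HH$.

Given $f$, let $\tilde f\in f+\R\Lambda Q+i\R Q$ be defined by $(\tilde f_1,\Lambda Q)=(\tilde f_2,\Lambda^2Q)=0$. Then
$$q(f)=\tfrac12(i\tilde f,\Lambda\tilde f)-\tfrac12(if,\Lambda f)$$
is a quadratic form of finite rank with Schwartz coefficients. By \eqref{kernel}, $g=\widetilde{\A f}-\A\tilde f$ belongs to $\R\Lambda Q+i\R Q$, so that $(ig,\Lambda\tilde f)=0$. Hence $H(f)+q'(f)\A f=H(\tilde f)$. If $f\in X$, then \eqref{SP} applies to $\tilde f$, and $f=P\tilde f$. We obtain
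\begin{equation}\label{SP2}
H(f)+q'(f)\A f=\|\nabla f\|_{L^2}^2+(\G_0f,f)\gtrsim\|f\|_\HH^2\quad\text{on }X\cap\HH,
\end{equation}
where $\G_0$ is localized of order $0$.

For a real vector field $\Xi$, let $\Lambda_\Xi=\Xi\cdot\nabla+\frac12\operatorname{div}\Xi$ and $\mathcal V_\Xi(f)=\frac12(if,\Lambda_\Xi f)+q(f)$. Integration by parts gives
\begin{multline}\label{vir}
\mathcal V_\Xi'(f)\A f=\Re\int\pa_j\Xi_k\,\pa_jf\,\pa_k\bar f-\frac14\int(\Delta\operatorname{div}\Xi)|f|^2\\
+(\G_0f,f)+\int Q\,(\Xi-y)\cdot\nabla Q\,(3f_1^2+f_2^2).
\end{multline}

The operator $\A$ is skew-adjoint and invertible on $X\cap H^1$ with the scalar product $(L\cdot,\cdot)$. On this space we set $\J=\A|\A|^{-1}$, so that $\J^2=-1$. The first part of the next lemma is a version of an observation of Buslaev and Perelman \cite{BP}, see also \cite{Cu}.

\begin{Lemma}[Homogeneous energy]\label{lemE}
{\rm (i)} On $X$ we have $\J=-i+\K$, with $\K$ localized of order $-1$.

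\noindent{\rm (ii)} Let $\G=-V-i\K$ and $\B=i\Delta-i\G$, so that $\B=\A-\J$ on $X$. The form
$$\E(f,g)=(i\B f,g)=(\nabla f,\nabla g)+(\G f,g)$$
is symmetric on $X\cap\HH$ and invariant under $e^{s\A}$ on $X\cap H^1$. Moreover, $\E(f,f)\sim\|\nabla f\|_{L^2}^2$ on $X\cap\HH$.
\end{Lemma}

Since $\B$ preserves $X$, we have $\E(f,Pg)=\E(f,g)$ for $f\in X$.

\begin{proof}
(i) Choose $j:\N\to\N$ with $j^2=-1$. Write $\hat\A=\A P+j(1-P)=\A_0+\hat V$, where $\A_0=-i(1-\Delta)$ and $\hat V$ is localized of order $0$. The operator $\hat\A$ has no real eigenvalue. By the Fredholm alternative, and a Neumann series for large $|r|$, the resolvent $R(r)=(r-\hat\A)^{-1}$ has norm $O(\langle r\rangle^{-1})$ on each $H^a$, for $r\in\R$.

On Sobolev spaces with any polynomial weight, $R_0(r)=(r-\A_0)^{-1}$ has norm $O(\langle r\rangle^{-1})$, and it gains one derivative with norm $O(\langle r\rangle^{-1/2})$. Hence
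$$R-R_0=R_0(\hat V+\hat VR\hat V)R_0$$
is localized of order $-1$, with bounds $O(\langle r\rangle^{-3/2})$. By the spectral theorem, $\frac1\pi\,\mathrm{p.v.}\int R\,dr=\J$ on $X$, and $\frac1\pi\,\mathrm{p.v.}\int R_0\,dr=-i$. We may thus take $\K=\frac1\pi\int(R-R_0)\,dr$.

(ii) On $X\cap H^1$ we have $\E(f,g)=(L(1-|\A|^{-1})f,g)$. This gives the invariance, and the symmetry follows by density.

We claim that a solution of $f_s=\A f$ of the form $\cos(\omega s)g+\sin(\omega s)g'$, with $\omega>0$ and $g,g'\in X\cap\HH$, is zero. Take $\Xi=y\varphi(y/R)$, where $\varphi=1$ for $|y|\le1$ and $\varphi=0$ for $|y|\ge2$. By one integration by parts and \eqref{loggrowth}, the second term in \eqref{vir} is at most
$$C\sqrt{\log R}\,\|(\nabla g,\nabla g')\|_{L^2(R<|y|<2R)}.$$
This tends to zero along a subsequence of $R=2^k$, because $\sum 1/k=\infty$. We integrate \eqref{vir} over a period and pass to the limit. The claim then follows from \eqref{SP2}.

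By Weyl's theorem, the spectrum of $|\A|$ below $1$ consists of eigenvalues. The claim excludes them, so $\E\ge0$. Suppose that $f_n\in X$, $\|\nabla f_n\|_{L^2}=1$ and $\E(f_n,f_n)\to0$. A weak limit $f\in X\cap\HH$ satisfies $(\G f,f)=-1$ and $\E(f,f)=0$. Then $\E(f,\cdot)=0$, that is $\A f=\J f$. Hence $\cos(s)f+\sin(s)\J f$ is a nonzero solution, which contradicts the claim.
\end{proof}

For $f\in X\cap H^1$ we define
\begin{gather*}
\zeta(f)=\A^{-1}\B f,\qquad f^+=\tfrac12(f+i\J f)=f+\tfrac i2\K f,\\
\TT f=(\B f)^+-i\Delta f^+=-i\G f+\tfrac i2\K\B f+\tfrac12\Delta\K f,\qquad \Gamma(f)=\int\TT f\in\mathbb C .
\end{gather*}
Since $\A$ is an isomorphism from $X\cap H^1$ to $X\cap H^{-1}$, we have $\|\zeta(f)\|_{H^1}\lesssim\|f\|_\HH$. The operator $\TT$ is localized of order $1$, so $\Re\Gamma$ and $\Im\Gamma$ are scalar products with Schwartz functions. From $(\J f)^+=-if^+$ and $\B\J=\J\B$ we get $\TT\J=-i\TT$. Therefore
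\begin{equation}\label{plus}
(\A f)^+=\A_0f^++\TT f,\qquad \Gamma(\A f)=-i\Gamma(f)+\Gamma(\A\zeta(f)).
\end{equation}

\begin{Lemma}[Control of the local norm]\label{lemflux}
For $f\in X\cap H^1$ and $R\ge1$,
$$|f|_\loc\lesssim|\Gamma(f)|+R^5\|\jy^{-4}\zeta(f)\|_{H^1}+R^{-1/2}\|f\|_\HH .$$
\end{Lemma}

\begin{proof}
Let $\|\jy^2g\|_{L^2}=1$. By Lemma \ref{lemE}, there is $\phi\in X$ with $\|\phi\|_\HH\lesssim1$ and $\E(\phi,h)=(g,Ph)$ for all $h\in\HH$. Thus $\|\jy^2\Delta\phi\|_{L^2}\lesssim1$, and taking $h$ constant gives $\int\Delta\phi=0$.

By duality, the weighted Poincar\'e inequality shows that $\Delta\phi$ is the divergence of a vector field bounded in $L^2(\jy dy)$. The Riesz transforms are bounded on this space, so $\|\jy^{1/2}\nabla\phi\|_{L^2}\lesssim1$. Hardy's inequality then gives $c\in\mathbb C$ with $|c|+\|\jy^{-1/2}(\phi-c)\|_{L^2}\lesssim1$. With $\varphi_R=\varphi(\cdot/R)$ and $\zeta=\zeta(f)$, we have
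$$(g,f)=\E(f,\phi)=(\G f,c)+(L\zeta,\varphi_R(\phi-c))+\E(f,(1-\varphi_R)(\phi-c)).$$
The last two terms are bounded by the last two terms in the statement. For the first one, use $\Gamma(f)=-i\int\G f+\frac i2\int\K\A\zeta$.
\end{proof}

\subsection{Uniform bounds in the energy space}

Given $\mathcal C^1$ parameters $(\la,x,\gamma)(t)$, we write
$$f^\flat=\frac{e^{i\gamma}}\la f\Big(\frac{\cdot-x(t)}\la\Big),\qquad \frac{ds}{dt}=\frac1{\la^2},\qquad D=\frac{\la_s}\la\Lambda+\frac{x_s}\la\cdot\nabla-i(\gamma_s-1).$$
The inverse of $f\mapsto f^\flat$ is denoted by $f\mapsto f^\sharp$. We let $P_tf=(Pf^\sharp)^\flat$ and $X_t=P_tH^1$. Note that
\begin{equation}\label{lab}
(\pa_t-i\Delta)f^\flat=\la^{-2}(f_s-\A_0f-Df)^\flat .
\end{equation}

The parameters are \emph{$K$-admissible} on $I=[t_-,t_+]$ if there is $T>t_+$ such that, with $\tau=T-t$,
\begin{equation}\label{adm}
K^{-1}\tau\le\la\le K\tau,\qquad |\la_t|+|x_t|+\la|\gamma_t-\la^{-2}|\le K,
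\end{equation}
and if $\tau_-=T-t_-$ is small enough in terms of $K$. The three coefficients of $D$ are then $O(\la)$. We consider the equation
\begin{equation}\label{lin}
\e_s=\A\e+PD\e+PF,\qquad \e\in X,\qquad z=\e^\flat .
\end{equation}
By \eqref{lab}, $z$ solves the Schr\"odinger equation with a bounded localized perturbation. For $F=0$ this defines a flow $U(t,t'):X_{t'}\to X_t$, which preserves the form $(if,g)$. The following proposition is the core of the paper.

\begin{Prop}[Linear control]\label{proplin}
Let the parameters be $K$-admissible.

\noindent{\rm (i) Boundedness.} For all $t_0\in I$, solutions of \eqref{lin} satisfy
$$\sup_I\|z\|_{H^1}\le C_K\Big(\|z(t_0)\|_{H^1}+\tau_-^\theta\sup_I\la^{-19/10}\|\jy^8F\|_{H^1}\Big).$$

\noindent{\rm (ii) Control of high frequencies.} Fix $K$ and $\tau_-$. Then $\|\pi_{>N}U(t,t_-)f\|_{H^1}\to0$ as $N\to\infty$, uniformly with respect to $t_+$, the parameters, $t\in I$, and $f\in X_{t_-}$ with $\|f\|_{H^2}\le1$.
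\end{Prop}

\begin{proof}
Constants may depend on $K$. For (i), we may assume by approximation that the data and $F$ are Schwartz in space, and by splitting $I$ that $t_0$ is an endpoint. The upper signs below refer to $t_0=t_-$ and the lower signs to $t_0=t_+$. Let $\zeta=\zeta(\e)$ and
\begin{gather*}
A=\sup_I\big(\|z\|_{H^1}+\la^{-19/10}\|\jy^8F\|_{H^1}\big),\qquad \sigma=\log\frac1\tau,\qquad d\sigma=\frac{dt}\tau,\\
\nn=\la^{-1}|\e|_\loc,\qquad \dd=\la^{-1}\|\jy^{-4}\zeta\|_{H^1},\qquad g=\la^{-1}e^{i\gamma}\Gamma(\e).
\end{gather*}
By \eqref{poinc}, $\|\e\|_\HH+\|\zeta\|_{H^1}\lesssim\la A$ and $|g|\lesssim\nn\lesssim A$. Let $I_j=I\cap\{2^{-j-1}\le\tau\le2^{-j}\}$. We call a function $h$ \emph{negligible} if $\int_{I_j}|h|^2d\sigma\lesssim2^{-\theta j}A^2$ for all $j$.

\step{1}{Morawetz estimate for $\zeta$}
We claim that
\begin{equation}\label{dsmall}
\int_{I_j}\dd^2\,d\sigma\lesssim2^{-j/2}A^2 .
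\end{equation}
We have $\A(\zeta_s-\A\zeta-PD\zeta)=\B PD\e-\A PD\zeta+\B PF$. Now $[\Delta,D]=2\frac{\la_s}\la\Delta$, and the operators $[\G,D]$, $[V,D]$, $(1-P)D$ are localized of order $0$ with bounds $O(\la)$. Hence $\B PD\e$ and $\A PD\zeta$ are both equal to $D\B\e=D\A\zeta$ up to $O(\la^2A)$ in $H^{-1}$. It follows that
$$\zeta_s=\A\zeta+D\zeta+O_{H^1}(\la^{19/10}A).$$

Take $\Xi=y\langle y/R\rangle^{-1}$ and $\psi=\langle y/R\rangle^{-3/2}$, so that $\nabla\Xi\ge\psi^2$ as a matrix. By \eqref{vir},
$$\mathcal V_\Xi'(\zeta)\A\zeta\ge\|\nabla(\psi\zeta)\|_{L^2}^2+(\G_0\psi\zeta,\psi\zeta)-CR^{-2}\|\zeta\|_{L^2}^2 .$$
Since $(1-P)(\psi\zeta)=O(R^{-2}\|\zeta\|_{L^2})$, \eqref{SP2} bounds this from below by $c\la^2\dd^2-CR^{-2}\la^2A^2$. The operators $\Lambda_\Xi$ and $\la^{-1}[\Lambda_\Xi,D]$ are of first order with coefficients $O(R)$. Thus $|\mathcal V_\Xi(\zeta)|\lesssim R\la^2A^2$ and
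$$\frac d{ds}\mathcal V_\Xi(\zeta)\ge c\la^2\dd^2-C\la^2A^2(R^{-2}+R\la^{9/10}).$$
The interval $I_j$ has length $O(2^j)$ in the variable $s$, and $d\sigma\sim\la\,ds$. Integrating with $R=2^{j/4}$ gives \eqref{dsmall}.

Lemma \ref{lemflux} with $R=\la^{-1/40}$ and the second identity in \eqref{plus} now give
\begin{equation}\label{ng}
\nn\lesssim|g|+\text{negligible},\qquad \tau^2|g_t|\lesssim\dd+\tau^{9/10}A .
\end{equation}

\step{2}{A Volterra equation for $g$}
We write $\tau'=T-t'$ and $r=|t-t'|$. Let $J_t$ be the interval between $t_0$ and $t$, and let
$$\MM h(t)=|h(t)|+\int_I\kappa(t,t')|h(t')|\,dt',\qquad \kappa=\frac{\tau^2}{\tau^4+r^2}+\frac\tau{(\tau+\tau')^2}.$$
If $\tau'/\tau\notin[\frac12,2]$, then $\kappa\,dt'\lesssim e^{-|\sigma-\sigma'|}d\sigma'$. Schur's test therefore shows that $\MM$ is bounded on $L^2(\sigma^\nu d\sigma)$ for $\nu\in\{0,\frac12\}$.

Let $z^+=(\e^+)^\flat$. By \eqref{plus} and \eqref{lab},
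$$(\pa_t-i\Delta)z^+=\la^{-2}(\TT\e+G)^\flat,\qquad \|\jy^8\TT\e\|_{H^{-1}}\lesssim\la\nn,\qquad\|\jy^8G\|_{L^2}\lesssim\la^{19/10}A .$$
Let $x_*=x(t_+)$, so that $|x(t)-x_*|\lesssim\tau$. We apply $e^{\tau^2\Delta}$ to the Duhamel formula for $z^+(t)$ and evaluate at $x_*$. The left hand side is $O(\nn(t))$, and the free term is
$$f_0(t)=\big[e^{(\tau^2+i(t-t_0))\Delta}z^+(t_0)\big](x_*).$$
With $a=\tau^2+i(t-t')$, the integral term is
$$\pm\int_{J_t}\frac{e^{i\gamma(t')}}{4\pi a\,\la(t')}\int(\TT\e+G)(t',y)\,\exp\Big(-\frac{|x(t')-x_*+\la(t')y|^2}{4a}\Big)dy\,dt'.$$
The exponential has modulus at most $1$, so $G$ contributes $O(\tau_-^{1/2}A)$. The difference between the exponential and $1$, and its gradient, are $O(\tau'^2\jy^2/|a|)$. Moreover $\tau'^2/|a|^2\lesssim\kappa+1$. Hence
$$\Big|\int_{J_t}\frac{g(t')}{r\mp i\tau^2}\,dt'\Big|\lesssim|f_0|+\tau_-^{1/2}A+\MM\nn .$$
For $t'\in I$ we have the elementary bounds
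$$\Big|\frac1{r\mp i\tau^2}-\frac{1-e^{-r/\tau^2}}r\Big|+\Big|\frac{1-e^{-r/\tau}}r-\frac{\mathbf 1_{t'<t}}{\tau'}\Big|\lesssim\kappa .$$
Define
$$h_k(t)=\int_{J_t}e^{-kr}g(t')\,dt',\qquad \mathcal S(t)=\int_{1/\tau}^{1/\tau^2}h_k(t)\,dk .$$
Let $\mathcal P(t)=\int_{t_-}^tg\,d\sigma$ if $t_0=t_-$, and $\mathcal P=0$ if $t_0=t_+$. We have shown that
\begin{equation}\label{volt}
|\mathcal S+\mathcal P|\lesssim|f_0|+\tau_-^{1/2}A+\MM\nn .
\end{equation}

\step{3}{Positivity}
We claim that for $\nu\in\{0,\frac12\}$,
\begin{equation}\label{key}
\int_I\sigma^\nu\nn^2\,d\sigma\lesssim\int_I\sigma^{\nu-2}|f_0|^2\,d\sigma+\tau_-^\theta A^2 .
\end{equation}
Let $\Phi=\int_{1/\tau}^{1/\tau^2}|h_k|^2dk$ and $\Theta=\int_{1/\tau}^{1/\tau^2}k|h_k|^2dk\ge\Phi/\tau$. We have $\pm\pa_th_k=g-kh_k$, and $k|h_k|\lesssim\MM g$ for $k=1/\tau$ and $k=1/\tau^2$. Therefore
$$\Re(\bar g\mathcal S)=\Theta\pm\tfrac12\Phi_t+O((\MM g)^2).$$
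The weight $\varpi=\sigma^{\nu-1}/\tau$ satisfies $|\varpi_t|\le\varpi/\tau$. Since $\Phi(t_0)=0$, we get $\pm\int\varpi\Phi_t\,dt\ge-\int\varpi\Theta\,dt$. Since $\sigma^{\nu-1}$ decreases and $\mathcal P(t_-)=0$, we also have
$$\int_I\varpi\Re(\bar g\mathcal P)\,dt=\frac12\int_I\sigma^{\nu-1}\pa_t|\mathcal P|^2\,dt\ge0 .$$
Together with \eqref{volt}, these inequalities yield
\begin{equation}\label{theta}
\int_I\sigma^{\nu-1}\Theta\,d\sigma\lesssim\int_I\sigma^{\nu-1}\big[\nn\,(|f_0|+\tau_-^{1/2}A)+(\MM\nn)^2\big]d\sigma .
\end{equation}

We now bound $\Theta$ from below. Let $k\ge k_0=\tau^{-15/8}$. Integrating by parts on $\{r\le\tau/2\}$, and using $|g|\lesssim A$ elsewhere, we find
$$|g-kh_k|\lesssim Ae^{-k_0\min(|t-t_0|,\tau/2)}+\int_{J_t\cap\{r\le\tau/2\}}e^{-k_0r}|g_t(t')|\,dt'.$$
By \eqref{dsmall}, \eqref{ng} and Young's inequality, the square of the right hand side has integral $O(2^{-j/4}A^2)$ on $I_j$ for the measure $d\sigma$. Since $\int_{k_0}^{1/\tau^2}dk/k=\sigma/8$, we deduce from \eqref{ng} that
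$$\nn\lesssim(\Theta/\sigma)^{1/2}+\text{negligible}.$$
We insert this into \eqref{theta}. The term $(\MM\nn)^2$ is absorbed because $\sigma$ is large, and \eqref{key} follows from the Cauchy--Schwarz inequality.

\step{4}{The free term}
In polar coordinates on the Fourier side,
$$f_0=\int_0^\infty e^{i\tau\omega-\tau^2\omega}\phi(\omega)\,d\omega,\qquad\int_0^\infty(1+\omega)|\phi|^2d\omega\lesssim\|z^+(t_0)\|_{H^1}^2\lesssim\|z(t_0)\|_{H^1}^2 .$$
On $I_j$ we split the integral at $\omega=2^j$. The low part is at most $\sum_{l\le j}\phi_l$, where $\phi_0=\int_0^1|\phi|$ and $\phi_l=\int_{2^{l-1}}^{2^l}|\phi|$. We have $\sum\phi_l^2\lesssim\|z(t_0)\|_{H^1}^2$. The high part is a Poisson integral evaluated at height $\tau^2$. By the maximal theorem and Plancherel's formula, its square has integral $O(2^j\int_{2^j}^\infty|\phi|^2)$ on $I_j$ for $d\sigma$. Summing in $j$ with the discrete Hardy inequality, we obtain
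\begin{equation}\label{free}
\int_I\sigma^{-2}|f_0|^2\,d\sigma\lesssim\|z(t_0)\|_{H^1}^2 .
\end{equation}

\step{5}{Proof of (i)}
Let $\e,\e'$ solve \eqref{lin} with $F=0$. In the derivative of $\la^{-2}\E(\e,\e')$, the operator $\A$ does not contribute. The contribution of $D$ to $(\nabla\e,\nabla\e')$ cancels the derivative of $\la^{-2}$. The remaining terms involve $[\G,D]$, $\frac{\la_s}\la\G$ and $(1-P)D$. Hence
\begin{equation}\label{bil}
\Big|\frac d{d\sigma}\la^{-2}\E(\e,\e')\Big|\lesssim\nn\,\nn' .
\end{equation}
For $\e'=\e$ and general $F$, there is the additional term $2\tau\la^{-4}(L\zeta,F)=O(\tau^{-1/10}A\,\dd)$. Its integral is $O(\tau_-^\theta A^2)$ by \eqref{dsmall}. Also $|\frac d{dt}\|z\|_{L^2}^2|\lesssim A^2$. Lemma \ref{lemE}, \eqref{key} with $\nu=0$, and \eqref{free} now give
$$\sup_I\|z\|_{H^1}^2\lesssim\|z(t_0)\|_{H^1}^2+\tau_-^\theta A^2 .$$
This proves (i), since $\tau_-$ is small.

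\step{6}{Proof of (ii)}
Constants may now depend on $\tau_-$. Let $z=U(\cdot,t_-)f$. Then $z^+(t_-)$ is bounded in $H^2$, so $f_0$ is bounded, and \eqref{key} gives $\int\sigma^{1/2}\nn^2d\sigma\lesssim1$.

Fix $N$, and let $t$ be a time at which $\la(t)\le\la_N$, where $\la_N$ is small. Let $z'=(\e')^\flat$ be the solution with $F=0$ and
$$z'(t)=z(t)-P_t\Pi_{N,x(t)}z(t).$$
The function $\Pi_{N,x(t)}z(t)$ vanishes on a ball around $x(t)$ whose radius depends only on $N$. Every localized term which involves it is thus $O_N(\la^\infty)$. By \eqref{flatten}, at time $t$,
$$\|z'-\pi_{>N}z\|_{H^1}\lesssim N^{-1},\qquad\la^{-2}\E(\e-\e',\e')=(\nabla\pi_{\le N}z,\nabla\pi_{>N}z)+O(N^{-1})=O(N^{-1}).$$
By Lemma \ref{lemE}, it follows that
\begin{equation}\label{tail}
c\|\pi_{>N}z(t)\|_{H^1}^2\le\la^{-2}\E(\e,\e')(t)+CN^{-1}.
\end{equation}

For $t'\in I$, the function $\phi=P_{t'}(iz'(t'))$ is bounded in $H^1$, by (i) and \eqref{poinc}. Hence
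$$\|z'(t')\|_{L^2}^2=(iz'(t'),\phi)=(iz'(t),U(t,t')\phi)\lesssim\|z'(t)\|_{L^2}\lesssim N^{-1}.$$
Thus $|\E(\e,\e')(t_-)|\lesssim N^{-1/2}$ and $\nn'\lesssim N^{-1/2}/\tau$. Moreover $\int\nn'^2d\sigma\lesssim1$. Splitting the integral at $\tau=N^{-1/4}$ gives
$$\int\nn\nn'\,d\sigma\lesssim N^{-1/4}+(\log N)^{-1/4}.$$
By \eqref{bil} and \eqref{tail}, $\|\pi_{>N}z(t)\|_{H^1}^2\lesssim(\log N)^{-1/4}$ whenever $\la(t)\le\la_N$. At the other times, $\|z(t)\|_{H^2}\le C(N)$ by Gronwall's lemma. These two bounds imply (ii).
\end{proof}

\section{Control of the flow in the pseudo conformal regime}\label{secdyn}

\subsection{Modulation equations}

Let $u$ be a solution with data in $\UU$, and let $e=\sqrt{1+|E(u)|}$. As long as $\|\nabla u(t)\|_{L^2}/e$ is large, the variational characterization of $Q$ and the implicit function theorem give the usual decomposition, see \cite{MR1,R}. There are unique $\mathcal C^1$ parameters $(\la,x,\gamma)$, with $\la\sim\|\nabla u\|_{L^2}^{-1}$, such that
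\begin{equation}\label{dec}
u^\sharp=Q+w,\qquad w=\chi+\e,\qquad\chi=-\tfrac{ib}4|y|^2Q+i\beta\cdot yQ+a\rho,\qquad\e\in X,
\end{equation}
and $\|w\|_{H^1}$ is small with $\alpha^*$. By uniqueness, the decomposition passes to weak $H^1$ limits when the parameters converge. From now on $e\la$ is small, and we write
$$z=\e^\flat,\qquad\mu=\frac b\la,\qquad Z=\|w\|_\HH,\qquad Y^2=\|\e\|_\HH^2+|\beta|^2 .$$
With $\mathcal R(w)=i(2Q|w|^2+Qw^2+|w|^2w)$, equation \eqref{nls} becomes
\begin{align}
\e_s&=\A\e+PD\e+P(D\chi+\mathcal R(w)),\label{eqe}\\
\chi_s&=\A\chi+DQ+(1-P)(Dw+\mathcal R(w)).\label{eqchi}
\end{align}

\begin{Lemma}[Modulation equations]
We have
\begin{gather}
\Big|\frac{\la_s}\la+b\Big|+\Big|\frac{x_s}\la-2\beta\Big|+|\gamma_s-1|\lesssim Z^2,\qquad|a|+|a_s|+|b_s|+|\beta_s|\lesssim Z^2+e^2\la^2,\label{mod}\\
\la\,\pp(u)=M(Q)\beta+\pp(\e)+O(Z^2),\label{mom}\\
c_Qb_s=H(\e)+(L\e,\Lambda\chi)+M(Q)|\beta|^2-\frac12\int|\e|^4-2\la^2E(u)+O(Z^3+Ze^2\la^2).\label{bs}
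\end{gather}
\end{Lemma}

\begin{proof}
We have $\la^2E(u)=-a(Q,\rho)+O(Z^2)$ and $(Q,\rho)=2c_Q$, which bounds $a$. The rest of \eqref{mod} follows from \eqref{kernel} by taking the components of \eqref{eqchi} in $\N$. Expanding $\pp(Q+w)$ gives \eqref{mom}.

Identity \eqref{bs} is the local virial identity of \cite{MR1} in our coordinates. Let $v=Q+w$. Then
$$iv_s=E'(v)+v+iDv,\qquad(iv,\Lambda Q)=-c_Qb,\qquad(E'(v)+v,\Lambda v)=2\la^2E(u).$$
We write $\Lambda Q=\Lambda v-\Lambda w$ and use $(iDQ,\Lambda Q)=0$ and \eqref{mod}. This gives
$$c_Qb_s=H(w)-\frac12\int|\e|^4-2\la^2E(u)+(iw,-b\Lambda^2Q+2\beta\cdot\nabla\Lambda Q)+O(Z^3).$$
Next, $H(w)=H(\e)+(L\e,\Lambda\chi)+(L\chi,\Lambda w)$, and by \eqref{kernel},
$$(L\chi,\Lambda w)=(iw,b\Lambda^2Q-2\beta\cdot\Lambda\nabla Q)+O(|a|Z).$$
Since $[\nabla,\Lambda]=\nabla$ and $2(iw,\beta\cdot\nabla Q)=M(Q)|\beta|^2$, we obtain \eqref{bs}.
\end{proof}

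Let $\tilde b=b+c_Q^{-1}\big(q(\e)-(i\e,\Lambda\chi)\big)=b+O(Z^2)$. We have $Z\lesssim|\tilde b|+Y+e^2\la^2$ and $\int|\e|^4\lesssim\|\e\|_{L^2}^2Y^2$. Hence \eqref{SP2}, \eqref{eqe}, \eqref{mod} and \eqref{bs} give
\begin{equation}\label{bt}
\tilde b_s\ge cY^2-C(e^2\la^2+|\tilde b|^3).
\end{equation}
The following criterion is a variant of the one in \cite{R}.

\begin{Lemma}[Criterion for log-log blow up]\label{lemloglog}
There is a universal $M_0$ such that, if $\tilde b(t_0)\ge M_0e\la(t_0)$, then $u$ blows up in the log-log regime at a time $T\le t_0+C\la(t_0)$.
\end{Lemma}

\begin{proof}
Let $\tilde\la=\la\exp(-C_1\tilde b)$, with $C_1$ large. As long as $\tilde b\ge M_0e\la/2$, \eqref{mod} and \eqref{bt} give
$$\tilde\la_s/\tilde\la\le-\tilde b/2,\qquad\tilde b_s\ge-\tilde b^2/10 .$$
Thus $\tilde\la$ decreases and $\tilde b\tilde\la^{-1/5}$ does not. The condition on $\tilde b$ and the decomposition therefore persist, and
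$$(\tilde\la^{9/5})_t\le-c\,\tilde b(t_0)\la(t_0)^{-1/5}.$$
It follows that $T\le t_0+C\la(t_0)$ and $\|\nabla u(t)\|_{L^2}=O((T-t)^{-5/9})$. Theorem \ref{MRthm} concludes the proof.
\end{proof}

\begin{Lemma}[A priori bound]\label{lemapriori}
Under the assumptions of Theorem \ref{main}, $Z\le C(u)\la$ near $T$.
\end{Lemma}

\begin{proof}
Here constants depend on $u$, and $\la\sim\tau=T-t$. By Lemma \ref{lemloglog}, $\tilde b<M_0e\la$ near $T$. Time reversal changes the sign of $\tilde b$. Since $u$ exists on $[0,t]$, the same lemma gives $\tilde b>-M_0e\la$ near $T$. Integrating \eqref{bt}, we get $\int_s^\infty Z^2\,ds\lesssim\tau$.

Let $\mathsf m=M(u)-M(Q)-(i\J\e,\e)$. We expand $2E(Q+w)+M(Q+w)$, using $(L\chi,\e)=0$ and $(L\e,\e)=\E(\e,\e)+(i\J\e,\e)$. This gives
$$\mathsf m=\E(\e,\e)+c_Qb^2+M(Q)|\beta|^2-\frac12\int|\e|^4+O(Z^3+\la^2).$$
Hence $cZ^2-C\la^2\le\mathsf m\le C(Z^2+\la^2)$. Since $(\e,D\e)=(\e,i|\e|^2\e)=0$, we also have
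$$\mathsf m_s=-2(\e+i\K\e,Dw+\mathcal R(w))=O(Z^3).$$
Thus $\mathsf m$ has a limit, which is zero because $\liminf Z=0$. We conclude that
$$Z^2(t)\lesssim\tau^2+\tau\sup_{[t,T)}Z,$$
and the lemma follows by taking the supremum over $[t,T)$.
\end{proof}

\subsection{Control of the radiation}

\begin{Lemma}[Comparison with the linear flow]\label{lemcomp}
Consider solutions whose parameters are $K$-admissible on an interval $I=[t_-,t_+]$, with $Z\le K\la$. Let $U$ be the linear flow associated with the parameters of the solution.

\noindent{\rm (i)} For $t,t'\in I$, $\|z(t)-U(t,t')z(t')\|_{H^1}\le C_K\tau_-^\theta$.

\noindent{\rm (ii)} Fix $K$, $t_-$, the parameters at $t_-$, and $z_0\in X_{t_-}$. Let
$$z^\circ(t)=z(t)-U(t,t_-)(z(t_-)-z_0).$$
Then $\|\pi_{>N}z^\circ(t)\|_{H^1}\to0$ as $N\to\infty$, uniformly with respect to the solution, $t_+$ and $t\in I$.
\end{Lemma}

\begin{proof}
(i) Let $h=\|\e\|_{W^{1,4}}$. By the local Cauchy theory and scaling, $\int h^4ds\lesssim1$ on intervals of unit length in $s$. Write $D\chi+\mathcal R(w)=F_1+i|\e|^2\e$. Then
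$$\|\jy^8F_1\|_{H^1}\lesssim\la(\la+\|\e\|_{L^\infty}).$$
Since $\|z\|_{H^1}\lesssim1$, the inequality of Brezis and Wainger \cite{BrW} gives $\|z\|_{L^\infty}^2\lesssim\log(2+\|z\|_{W^{1,4}})$. When $h\le1/\la$, we thus have $\|\e\|_{L^\infty}\lesssim\la\sqrt\sigma$. Hence $F=\mathbf 1_{h\le1/\la}F_1$ satisfies $\|\jy^8F\|_{H^1}\lesssim\la^{19/10}$.

When $h>1/\la$, we use $\|\e\|_{L^\infty}\lesssim h$. The remaining source $F_2=\mathbf 1_{h>1/\la}F_1+i|\e|^2\e$ therefore satisfies
$$\int_I\|(PF_2)^\flat\|_{H^1}\,ds\lesssim\int_I\big(\|\e\|_{L^\infty}^2+\mathbf 1_{h>1/\la}h\big)ds\lesssim\int_I\la^2(\sigma+h^4)\,ds\lesssim\tau_-^{1/2}.$$
We apply Proposition \ref{proplin}(i), directly for $F$ and through Duhamel's formula for $F_2$.

(ii) Fix a small $\tau_2>0$, and consider first the times $t\le t_2=T-\tau_2$. Constants may depend on $\tau_2$. On this interval $z$ is bounded in $L^4W^{1,4}$, $(\pa_t-i\Delta)z$ is bounded in $L^1L^2$, and
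$$(\pa_t-i\Delta)z^\circ=i|z|^2z+G,\qquad z^\circ(t_-)=z_0,\qquad\|\langle x\rangle G\|_{L^2H^1}\lesssim1 .$$
By the dual local smoothing estimate \cite{CS}, the contribution of $G$ is bounded in $H^{3/2}$.

For the cubic term we use Bourgain's bilinear estimate \cite{Bo}: for $N_1\le N$,
$$\|e^{it\Delta}\pi_{\le N_1}f\ e^{it\Delta}\pi_{>N}g\|_{L^2_{t,x}}\lesssim(N_1/N)^{1/2}\|f\|_{L^2}\|g\|_{L^2}.$$
Let $\phi=e^{it\Delta}\pi_{>N}g$ with $\|g\|_{L^2}=1$. We split $z$ at frequency $N_1=N^{1/3}$, and use Duhamel's formula for the low part and H\"older's inequality for the high part. This gives $\|z\phi\|_{L^2_{t,x}}\lesssim N^{-1/3}$, and hence $\iint|\nabla z||z|^2|\phi|\lesssim N^{-1/3}$. By duality, the claim holds for $t\le t_2$.

If $t_2<t_+$, we can therefore write $z^\circ(t_2)=f+O_{H^1}(\tau_2)$, where $f=P_{t_2}\pi_{\le N_2}z^\circ(t_2)$ and $N_2$ depends on $\tau_2$ but not on the solution. By (i), for $t\ge t_2$,
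$$z^\circ(t)=U(t,t_2)f+O_{H^1}(\tau_2^\theta),$$
with a constant depending only on $K$. We apply Proposition \ref{proplin}(ii) and then let $\tau_2\to0$.
\end{proof}

If $Z\lesssim\la$, then \eqref{mod}--\eqref{bs} take the form
\begin{equation}\label{ode0}
\begin{gathered}
\la_t=-\mu+O(\la),\qquad x_t=2\beta/\la+O(\la),\qquad M(Q)\beta/\la=\pp(u)-\pp(z)+O(\la),\\
c_Qb_t=2E(z)-2E(u)+M(Q)|\beta/\la|^2+O(\nn+\la).
\end{gathered}
\end{equation}
Moreover, \eqref{poinc} shows that for fixed $z^*\in H^1$, uniformly with respect to $x(t)$,
\begin{equation}\label{nsmall}
\nn\lesssim\|z-z^*\|_{H^1}+o(1)\quad\text{as }\la\to0 .
\end{equation}
Given $(z^*,\ell,\xi)$, we define
\begin{gather*}
E_*=E(z^*)+\tfrac12c_Q\ell^2+\tfrac12M(Q)|\xi|^2,\qquad\pp_*=\pp(z^*)+M(Q)\xi,\\
\dist(t)=\|z(t)-z^*\|_{H^1}+|E(u)-E_*|+|\pp(u)-\pp_*| .
\end{gather*}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Lemma \ref{lemapriori} and \eqref{mod}, Lemma \ref{lemcomp} applies on $[t_-,t_+]$ for some $t_-<T$ and all $t_+\in(t_-,T)$. With $z_0=z(t_-)$, it shows that the high frequencies of $z(t)$ are uniformly small in $H^1$. By \eqref{lab} and \eqref{eqe}, $z_t-i\Delta z$ is bounded in $L^1+L^2$, so $z(t)$ converges in $H^{-2}$. Hence $z(t)\to z^*$ in $H^1$.

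By \eqref{ode0} and \eqref{nsmall}, $\beta/\la$ has a limit $\xi$ and $b_t$ has a limit $-\ell_0$. Then $b=(\ell_0+o(1))\tau$ and $\la^2=(\ell_0+o(1))\tau^2$. By \eqref{speed}, $\ell_0=\ell^2$ with $\ell>0$. We have obtained
\begin{equation}\label{limits}
\mu\to\ell,\qquad\beta/\la\to\xi,\qquad\dist(t)\to0 .
\end{equation}
Since $a=O(\la^2)$, \eqref{asym} follows from \eqref{dec}.
\end{proof}

\subsection{The two exits}

Fix $z^*\in H^1$, $\ell>0$ and $\xi\in\R^2$, and let $\bar\mu=10\ell+2M_0\sqrt{2+|E_*|}$. In the next proposition, constants depend only on $(z^*,\ell,\xi)$.

\begin{Prop}[Control up to the exit]\label{propexit}
For each small $\delta>0$ there is $\la_\delta\in(0,\delta)$ with the following property. Assume that at some time $t_0$,
$$\la<\la_\delta,\qquad|\mu|\le5\ell,\qquad\dist\le\delta .$$
Then for $t\ge t_0$, as long as $\la\le\la_\delta$ and $|\mu|\le\bar\mu$,
\begin{equation}\label{ode}
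\dist\lesssim\delta,\qquad Z\lesssim\la,\qquad|\la_t+\mu|+|\la\mu_t-\mu^2+\ell^2|\lesssim\delta .
\end{equation}
Moreover, let $t_1$ be one of these times.
\begin{itemize}
\item[(a)] If $\mu(t_1)\ge2\ell$, then $u$ blows up in the log-log regime at a time $t_1+O(\la(t_1))$.
\item[(b)] If $\mu(t_1)\le\ell/2$, then $u$ exists until $\la$ reaches $\la_\delta$. From $t_1$ until then, $\mu\in[-5\ell,\ell/2]$ and $\la(t)\sim\la(t_1)+t-t_1$.
\end{itemize}
\end{Prop}

\begin{proof}
We bootstrap the bound $\dist\le\delta_0$, where $\delta_0$ is small and fixed, and $\delta\ll\delta_0$. From \eqref{poinc}, \eqref{mod} and \eqref{mom} we get $Z\lesssim\la$. Then \eqref{ode0} and \eqref{nsmall} give
\begin{equation}\label{ode1}
|\la_t+\mu|+|\la\mu_t-\mu^2+\ell^2|\lesssim\dist+\delta,\qquad|x_t|\lesssim1 .
\end{equation}
In particular $\mu\ge-5\ell$, and $\mu$ can cross the values $\pm\ell/2$ only downwards. There are thus at most three consecutive phases.
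\begin{itemize}
\item While $\mu\ge\ell/2$, we have $-\la_t\sim1$.
\item While $|\mu|\le\ell/2$, we have $|(\log\la)_t|\lesssim1/\la\lesssim-\mu_t$. So $\la$ changes by a bounded factor, and this phase lasts $O(\la)$.
\item While $\mu\le-\ell/2$, we have $\la_t\sim1$.
\end{itemize}
On compact subintervals of each of the first two phases, the parameters are $K$-admissible with $T=t_++\la(t_+)$ and $K=K(z^*,\ell,\xi)$. The same is true in the third phase after the time reversal $u\mapsto\bar u(-t)$. The total duration and $|x(t)-x(t_0)|$ are $O(\la_\delta)$.

Choose $N=N(\delta)$ so that $\phi=\Pi_{N,x(t_0)}z^*$ satisfies $\|\phi-z^*\|_{H^1}\le\delta$. If $\la_\delta$ is small, then $\phi$ vanishes on a fixed ball around $x(t)$. Since $\phi^\sharp_s=(D-i)\phi^\sharp$, the function $P\phi^\sharp$ solves \eqref{lin} with
$$F=-i\Delta\phi^\sharp-iV\phi^\sharp+D(1-P)\phi^\sharp,\qquad\|(PF)^\flat\|_{H^1}\le C_\delta\la^2 .$$
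By Proposition \ref{proplin}(i), Duhamel's formula and Lemma \ref{lemcomp}(i), for $t,t'$ in the same phase,
$$\|z(t)-\phi\|_{H^1}\le C_K\|z(t')-\phi\|_{H^1}+C_\delta\la_\delta^\theta .$$
We use this at most three times and take $\la_\delta$ small. This gives $\dist\lesssim\delta$, which closes the bootstrap and proves \eqref{ode} and (b).

In case (a), we have $\la\mu_t\ge\mu^2/2$ and $-2\mu\le\la_t<0$ after $t_1$. So $\mu$ reaches $\bar\mu$ in time $O(\la(t_1))$, with $\la\sim\la(t_1)$. At that time $\tilde b=\bar\mu\la+O(\la^2)\ge M_0e\la$, and Lemma \ref{lemloglog} applies.
\end{proof}

\begin{Lemma}[Scattering]\label{lemscat}
Take $(z^*,\ell,\xi)=(0,1,0)$. There is $\alpha_1>0$ such that, if $\la+\dist\le\alpha_1$ and $-5\le\mu\le\frac12$ at some time, then the solution scatters forward.
\end{Lemma}

\begin{proof}
Otherwise, take counterexamples $v_n$ with $\alpha_1\to0$. Then $M(v_n)\to M(Q)$. We apply Proposition \ref{propexit}(b) with a fixed $\delta$. After translations, $\la=\la_\delta$ and $x=0$ at time $0$, and the initial times converge along a subsequence to some $t_\infty<0$.

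A weak limit $v$ of $v_n$ solves \eqref{nls} on $(t_\infty,0]$. It has $M(v)\le M(Q)$ and $\la(t)\sim t-t_\infty$, so it blows up at $t_\infty$. By \cite{W1,M}, $M(v)=M(Q)$ and $v$ is equal to $S$ up to the symmetries. Hence $v$ scatters forward, and $v_n(0)\to v(0)$ strongly in $L^2$. This contradicts the $L^2$ stability of scattering.
\end{proof}

\section{Instability of pseudo conformal solutions}\label{secproof}

\subsection{Flat regular parts}

We use the deformation of $S$ introduced in \cite{MRS}, with a Taylor polynomial as its profile. Fix a large integer $m$. The operator $L$ is invertible on real radial functions. So there is a polynomial $Q_\eta=Q-\frac\eta4\rho+\cdots$ of degree $m$ in $\eta$, with real radial Schwartz coefficients, such that
$$\Delta Q_\eta-Q_\eta-\tfrac\eta4|y|^2Q_\eta+Q_\eta^3=O(\eta^{m+1}).$$
For $p=(\la,x,\gamma,b,\beta,\eta)$, let $W_p=\big(Q_\eta e^{-ib|y|^2/4+i\beta\cdot y}\big)^\flat$. We record three facts.

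First, given $\eta$ and $\mathbf c=(T,\ell,\xi,x_0,\gamma_0)$, let $W_{\mathbf c,\eta}(t)=W_{p(t)}$, where $\tau=T-t$ and
\begin{equation}\label{explicit}
\la^2=\ell^2\tau^2+\frac\eta{\ell^2},\quad b=\ell^2\tau,\quad\beta=\la\xi,\quad x=x_0-2\xi\tau,\quad\gamma=\gamma_0+\int_\tau^1(\la^{-2}+|\xi|^2)\,d\tau'.
\end{equation}
A direct computation shows that, when $\la\sim\tau$, $W_{\mathbf c,\eta}$ solves \eqref{nls} up to an error $O(\tau^{2m-3})$ in $H^3$. Every $p$ with $0<b\ll\ell^2:=(b^2+\eta)/\la^2$ lies on such a trajectory.

Second, the derivatives of $W_p$ with respect to $p$ at $(1,0,\dots,0)$ form a basis of $\N$. For small $\chi\in\N$, the inverse function theorem gives $p$ such that $(1-P)(W_p-Q)=\chi$. We set $\Omega(\chi)=P(W_p-Q)$, which is $O(|\chi|^2)$ in $H^1$. If $\chi$ is as in \eqref{dec}, then
\begin{equation}\label{Omega}
(Q+\chi+\Omega(\chi))^\flat=W_{p'},\qquad|\la'/\la-1|+|b'-b|+|\beta'-\beta|+|\eta'+4a|\lesssim|\chi|^2 .
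\end{equation}

Third, let $|b|+|\beta|+\sqrt{|\eta|}\lesssim\la\to0$. Let $f$ have small mass, be bounded in $H^1$, and vanish on a fixed ball around $x$. Then $v=W_p+f$ satisfies
\begin{equation}\label{inv}
2E(v)=2E(f)+c_Q\frac{b^2+\eta}{\la^2}+M(Q)\frac{|\beta|^2}{\la^2}+O(\la),\qquad\pp(v)=\pp(f)+M(Q)\frac\beta\la+O(\la).
\end{equation}
With the parameters $(\la,x,\gamma)$, the orthogonality conditions in \eqref{dec} hold for $v$ up to $O(\la^2)$. Its decomposition therefore satisfies
\begin{equation}\label{decW}
\mu=b/\la+O(\la),\qquad\|z-f\|_{H^1}=O(\la).
\end{equation}

The next proposition says that, for a flat radiation, changing $\eta$ at a late time has little effect on the past. It plays the role of the backwards control and the conditional uniqueness in \cite{MRS}. Its proof is given in Appendix A.

\begin{Prop}[Backwards stability for a flat radiation]\label{propflat}
For each $K$ there is $m$ such that the following holds. Let $\mathbf c_n$ and $t_n<T_n$ satisfy
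$$\tau_n=T_n-t_n\to0,\qquad K^{-1}\le\ell_n\le K,\qquad|\xi_n|\le K .$$
For $j=1,2$, let $\eta_n^j$ be such that $K^{-1}\le\la(t_n)/\tau_n\le K$ in \eqref{explicit}. Let $f_n$ be bounded in every $H^k$ and vanish on a ball of fixed radius around $x_{0,n}$. Let $v_n^j$ solve \eqref{nls} with
$$v_n^j(t_n)=W_{\mathbf c_n,\eta_n^j}(t_n)+f_n+O_{H^3}(\tau_n^m).$$
Then for every small enough $\tau_0>0$, $v_n^j$ exists on $[T_n-\tau_0,t_n]$ for $n$ large, and
$$\|(v_n^1-v_n^2)(T_n-\tau_0)\|_{H^3}\to0 .$$
\end{Prop}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}(i) and (iii)]
\mbox{}
\step{1}{Trapped solutions}
Let $(z^*,\ell,\xi)$ be given by part (ii), and fix a small $\delta$. By \eqref{limits}, there is $t_1<T$ such that $u$ satisfies $\la<\la_\delta$, $\dist<\delta$ and $\ell/2<\mu<2\ell$ on $[t_1,T)$. Proposition \ref{propexit} applies to all solutions which are close to $u$ at time $t_1$. We call such a solution \emph{trapped} if $\ell/2<\mu<2\ell$ for as long as it exists after $t_1$.

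We claim that there are solutions which are not trapped arbitrarily close to $u$. Assume on the contrary that, for some small $r>0$,
\begin{equation}\label{contra}
\text{every solution with }\|v(t_1)-u(t_1)\|_{H^1}\le2r\text{ is trapped.}
\end{equation}
By \eqref{ode}, these solutions satisfy $-3\ell\le\la_t\le-\ell/4$ and $Z\lesssim\la$ up to their blow up time.

\step{2}{Flattening the radiation}
Let $X_{t_1}$ and $z_0\in X_{t_1}$ be the space and the radiation associated with $u(t_1)$, and let
$$\mathbf B=\{h\in X_{t_1}:\ \|h\|_{H^1}\le r\}.$$
For $h\in\mathbf B$, let $v_h$ be the solution with $v_h(t_1)=u(t_1)+h$. At time $t_1$ it has the same parameters as $u$, and its radiation is $z_h(t_1)=z_0+h$.

Given a small $\la_+>0$, let $t_+=t_+(h)$ be the time at which the scale of $v_h$ equals $\la_+$. The parameters of $v_h$ are $K$-admissible on $[t_1,t_+]$, with $K$ independent of $h$ and $\la_+$. Let $U_h$ be the associated linear flow, and set
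$$z_h^\circ=z_h(t_+)-U_h(t_+,t_1)h,\qquad f_h=\Pi_{N,x(t_+)}z_h^\circ .$$
The functions $z_h^\circ$ are bounded in $H^1$. By Lemma \ref{lemcomp}(ii) and \eqref{flatten}, we can fix $N$, \emph{independently of $h$ and $\la_+$}, such that
$$\|f_h-z_h^\circ\|_{H^1}\le\frac r{2C_K},$$
where $C_K$ is the constant in Proposition \ref{proplin}(i). Using the decomposition of $v_h$ at time $t_+$, we define
$$\Psi(h)=U_h(t_1,t_+)\big[P_{t_+}f_h+\Omega(\chi(t_+))^\flat-z_h^\circ\big].$$
The bracket belongs to $X_{t_+}$. Moreover $P_{t_+}f_h-f_h=O(\la_+^\infty)$ in $H^3$, and $\|\Omega(\chi(t_+))^\flat\|_{H^1}\lesssim\la_+$. For $\la_+$ small, Proposition \ref{proplin}(i) thus shows that $\Psi$ maps $\mathbf B$ into itself.

We check that $\Psi$ is weakly continuous for fixed $\la_+$. Let $h_k\rightharpoonup h$. As long as their scale exceeds $\la_+/2$, the $v_{h_k}$ are bounded in $H^1$ and their parameters are uniformly Lipschitz. Hence $v_{h_k}$ converges weakly to $v_h$, uniformly in time, and the parameters converge uniformly. Their derivatives converge too, since they are determined by \eqref{eqchi}, which involves only localized quantities. As $\la_t\le-\ell/4$, we get $t_+(h_k)\to t_+(h)$. By \eqref{lab}, the generator of $U_{h_k}$ is $i\Delta$ plus a bounded operator on $H^1$, and this operator converges in norm. Therefore $\Psi(h_k)\rightharpoonup\Psi(h)$.

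The set $\mathbf B$ is convex, and it is compact and metrizable for the weak topology. By the Schauder--Tychonoff theorem, $\Psi$ has a fixed point $h$. For this $h$,
$$z_h(t_+)=z_h^\circ+U_h(t_+,t_1)h=P_{t_+}f_h+\Omega(\chi(t_+))^\flat .$$
We now let $\la_+\to0$ along a sequence and use \eqref{Omega}. We obtain solutions $v_n$ and times $t_n$ such that
$$\|v_n(t_1)-u(t_1)\|_{H^1}\le r,\qquad v_n(t_n)=W_{p_n}+f_n+O_{H^3}(\la_n^\infty),\qquad\la_n\to0 .$$
Since $N$ is fixed, $f_n$ is bounded in every $H^k$ and vanishes on a ball of fixed radius around the center of $W_{p_n}$.

\step{3}{Contradiction}
By \eqref{mod} and \eqref{Omega}, we have $b_n/\la_n\in[\ell/3,3\ell]$ and $|\beta_n|+\sqrt{|\eta_n|}\lesssim\la_n$. By \eqref{ode} and \eqref{inv},
$$\ell_n^2:=(b_n^2+\eta_n)/\la_n^2=\ell^2+O(\delta),\qquad\xi_n:=\beta_n/\la_n=\xi+O(\delta).$$
Hence $W_{p_n}=W_{\mathbf c_n,\eta_n}(t_n)$ with $\tau_n=b_n/\ell_n^2\sim\la_n$. Let $\tilde v_n$ be the solution with
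$$\tilde v_n(t_n)=W_{\mathbf c_n,\tilde\eta_n}(t_n)+f_n,\qquad\tilde\eta_n=8\ell_n^4\tau_n^2 .$$
For $n$ large, the assumptions of Proposition \ref{propflat} hold with a constant $K$ which depends only on $(\ell,\xi)$. So $m$ can be fixed at the outset.

For $\tau_0$ small we have $T_n-\tau_0>t_1$, and $v_n$ is bounded in $H^1$ on $[t_1,T_n-\tau_0]$. Proposition \ref{propflat} and the Cauchy theory show that $\tilde v_n$ exists on $[t_1,t_n]$ and that $\|\tilde v_n(t_1)-v_n(t_1)\|_{H^1}\to0$. By \eqref{contra}, $\tilde v_n$ is trapped for $n$ large. But by \eqref{explicit} and \eqref{decW}, it satisfies
$$\mu(t_n)=\ell_n/3+o(1)<\ell/2 .$$
This contradiction proves the claim of step 1.

\step{4}{Conclusion}
There are thus solutions $u_n$ with $u_n(t_1)\to u(t_1)$ for which $\mu$ reaches $2\ell$ or $\ell/2$, at a first time $t_n$. By continuity of the flow, $u_n\to u$ in $H^1$ on compact subsets of $[0,T)$. Since $\la_t\le-\ell/4$ on $[t_1,t_n]$, it follows that $t_n\to T$ and $\la(t_n)\to0$. We extract a subsequence along which $\mu(t_n)$ is constant. Proposition \ref{propexit} then gives (a), or (b) with $\tau_0\sim\la_\delta$.

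Under the assumptions of (iii), with $\alpha_0$ and $\delta$ small, Lemma \ref{lemscat} applies at time $t_n$ in case (b). This proves (iii).

Finally, in case (a), $u_0$ lies on the boundary of the log-log set, which is open. In case (b), it lies on the boundary of the open set of data whose lifespan exceeds $T'$, for a rational $T'\in(T,T+\tau_0)$. The boundary of an open set is nowhere dense, so the data which lead to \eqref{speed} form a meagre set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
\mbox{}
\step{1}{The two sequences}
We use the reference values $(z^*,1,0)$ and take $\mathbf c=(0,1,0,0,0)$. Choose $f_n\in\mathcal C_c^\infty(\R^2\setminus\{0\})$ with $f_n\to z^*$ in $H^1$. For $t_n<0$, let $u_n^\pm$ be the solutions with
$$u_n^\pm(t_n)=W_{\mathbf c,\eta_n^\pm}(t_n)+f_n,\qquad\eta_n^+=-\tfrac89t_n^2,\qquad\eta_n^-=8t_n^2 .$$
If $t_n\to0$ fast enough, these data belong to $\UU$. By \eqref{inv} and \eqref{decW}, they satisfy $\dist\to0$, with $\mu\to3$ for $u_n^+$ and $\mu\to\frac13$ for $u_n^-$. By Proposition \ref{propexit}, $u_n^+$ blows up in the log-log regime at a time $O(|t_n|)$, and $u_n^-$ exists up to a fixed positive time.

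Time reversal changes the sign of $\mu$, so Proposition \ref{propexit}(b) applies backwards to both sequences. Hence there is a small $t_0<0$ such that, for $n$ large,
\begin{equation}\label{back}
\la(t)\sim|t|,\qquad|x(t)|\lesssim|t|\qquad\text{on }[t_0,t_n].
\end{equation}
Since $\delta$ is arbitrary in that proposition, we also have
\begin{equation}\label{back2}
\lim_{t\uparrow0}\ \limsup_{n\to\infty}\|z_n^\pm(t)-z^*\|_{H^1}=0 .
\end{equation}

For fixed $f_n$, we apply Proposition \ref{propflat} along a sequence of starting times tending to $0$. By \eqref{back} and the Lipschitz continuity of the flow, its conclusion propagates back to $t_0$. We may therefore choose $|t_n|$ so small that
$$\|u_n^+(t_0)-u_n^-(t_0)\|_{H^1}\le1/n .$$

\step{2}{Compactness}
Along a subsequence, $u_n^+(t)\rightharpoonup u(t)$ in $H^1$ for all $t\in[t_0,0)$, where $u$ solves \eqref{nls}, and the parameters converge. By \eqref{back} and \eqref{back2}, $u$ satisfies \eqref{speed} with $T=0$, $x(t)\to0$ and $z(t)\to z^*$. Moreover,
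$$\lim_{t\uparrow0}\ \limsup_{n\to\infty}\|u_n^+(t)-u(t)\|_{H^1}=0 .$$
The quantity $\lim_n\|u_n^+(t)-u(t)\|_{L^2}^2=\lim_nM(u_n^+)-M(u)$ does not depend on $t$, so it is zero. The convergence is thus strong in $L^2$ and in $L^4$. In the same way,
$$\tfrac12\lim_n\|\nabla(u_n^+-u)(t)\|_{L^2}^2=E_*-E(u)$$
does not depend on $t$ and is zero. Hence $u_n^\pm(t_0)\to u(t_0)$ in $H^1$, $E(u)=E_*$ and $\pp(u)=\pp_*$.

Theorem \ref{main}(ii) and \eqref{limits} now give \eqref{asym} with $\xi=0$ and $\ell=1$. If $\|z^*\|_{H^1}\le\alpha_0$, Lemma \ref{lemscat} applies forward to $u_n^-$, and backwards to $u_n^\pm$ and $u$. This concludes the proof.
\end{proof}

\section*{Appendix A}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We prove Proposition \ref{propflat}. Let $z_n$ be the solution of \eqref{nls} with $z_n(t_n)=f_n$. It is bounded in every $H^k$ on an interval of fixed length. All its derivatives vanish at $t=t_n$ on a fixed ball around $x_{0,n}$. By Taylor's formula, for $t\le t_n$,
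\begin{equation}\label{flat}
|\pa_x^\alpha z_n(t,x)|\lesssim(\tau+|x-x_{0,n}|)^{2m},\qquad|\alpha|\le3,\quad\tau=T_n-t .
\end{equation}
Let $W$ be one of the $W_{\mathbf c_n,\eta_n^j}$, and let $\mathsf f(v)=|v|^2v$. The ratio $\la/\tau$ is monotone in \eqref{explicit}. So for $t\le t_n$ we have $\la\sim\tau$ and $|b|+|\beta|+\sqrt{|\eta|}\lesssim\tau$.

\step{1}{Polynomial bound for the linearized flow}
We claim that there is $\mathsf p=\mathsf p(K)$, independent of $m$ for $m$ large, with the following property. If $\tau_0$ is small, solutions of
\begin{equation}\label{linW}
ih_t+\Delta h+\mathsf f'(W)h+\mathsf f'(z_n)h=0
\end{equation}
satisfy
\begin{equation}\label{poly}
\|h(t)\|_{H^3}\le\tau(t')^{-\mathsf p}\|h(t')\|_{H^3}\qquad\text{for }T_n-\tau_0\le t\le t'\le t_n .
\end{equation}
We take $\tau_0$ small in terms of $m$ and of the bounds on $z_n$. The constants in this step then depend only on $K$, and $C_0$ denotes an absolute exponent.

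With the parameters of $W$, we have $h^\sharp_s=\A h^\sharp+Dh^\sharp+O_{H^3}(\tau\|h^\sharp\|_{H^3})$. The form
$$\mathcal I=(L\A Ph^\sharp,\A Ph^\sharp)\sim\|Ph^\sharp\|_{H^3}^2$$
is invariant under $e^{s\A}$. Commuting with $D$, whose coefficients are $O(\tau)$, we get
$$|\mathcal I_t|\lesssim\tau^{-1}\|h^\sharp\|_{H^3}^2 .$$

Let $k_l=(ih,\pa_lW)$, where $\pa_l$ runs over the derivatives with respect to the eight constants $(\mathbf c,\eta)$. Differentiating the equation of $W$ and using \eqref{flat}, we see that $\pa_lW$ solves \eqref{linW} up to $O(\tau^{2m-C_0})$ in $L^2$. The flow of \eqref{linW} preserves the form $(if,g)$, so
$$|k_t|\lesssim\tau^{2m-C_0}\|h\|_{L^2}.$$
By \eqref{explicit}, the Jacobian matrix of $(\mathbf c,\eta)\mapsto p(t)$ and its inverse are bounded by a fixed power of $1/\tau$. After renormalization, the derivatives $\la\pa_\la,\la\pa_x,\pa_\gamma,\pa_b,\pa_\beta,\pa_\eta$ of $W_p$ are within $O(\tau)$ of a basis of $\N$. Therefore
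$$\|(1-P)h^\sharp\|_{H^3}\lesssim\tau^{-C_0}|k|+\tau\|h^\sharp\|_{L^2},\qquad|k|\lesssim\tau^{-C_0}\|h\|_{L^2}.$$
It follows that $\mathcal I_1=\mathcal I+\tau^{-2C_0}|k|^2$ satisfies, for $m\ge C_0$,
$$\|h^\sharp\|_{H^3}^2\lesssim\mathcal I_1\lesssim\tau^{-4C_0}\|h^\sharp\|_{H^3}^2,\qquad|(\mathcal I_1)_t|\lesssim\tau^{-1}\mathcal I_1 .$$
Gronwall's lemma gives \eqref{poly}.

\step{2}{Backwards control}
Take $m=2\mathsf p+10$, where we may assume $\mathsf p\ge C_0$. Let $h=v_n^j-W_{\mathbf c_n,\eta_n^j}-z_n$. We have $\|W\|_{H^3}\lesssim\tau^{-3}$. By \eqref{flat}, as long as $\|h\|_{H^3}\le1$, $h$ solves \eqref{linW} with a source of size $O(\tau^m+\tau^{-3}\|h\|_{H^3}^2)$ in $H^3$. By \eqref{poly},
$$\|h(t)\|_{H^3}\lesssim\tau_n^{m-\mathsf p}+\int_t^{t_n}\tau'^{-\mathsf p}\big(\tau'^m+\tau'^{-3}\|h(t')\|_{H^3}^2\big)dt'.$$
For $\tau_0$ small, a continuity argument shows that $v_n^j$ exists on $[T_n-\tau_0,t_n]$, with
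\begin{equation}\label{hsmall}
\|h(t)\|_{H^3}\le\tau^{\mathsf p+9}.
\end{equation}

\step{3}{Comparison of the two solutions}
Fix $\tau_1\in(0,\tau_0)$. Since $\eta_n^j\to0$, the difference $W_{\mathbf c_n,\eta_n^1}-W_{\mathbf c_n,\eta_n^2}$ tends to $0$ in $H^3$, uniformly for $\tau\in[\tau_1,\tau_0]$. By \eqref{hsmall}, for $n$ large, both $v_n^j$ are within $2\tau^{\mathsf p+9}$ of $W_{\mathbf c_n,\eta_n^1}+z_n$ on this interval. Their difference $h$ thus solves \eqref{linW} with a source of size $O(\tau^{\mathsf p+6}\|h\|_{H^3})$. By \eqref{poly} and Gronwall's lemma,
$$\limsup_{n\to\infty}\|(v_n^1-v_n^2)(T_n-\tau_0)\|_{H^3}\lesssim\tau_1^{-\mathsf p}\,\tau_1^{\mathsf p+9}.$$
Letting $\tau_1\to0$ concludes the proof of Proposition \ref{propflat}.\qed

\end{document}
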